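\documentclass[12pt]{amsart}

\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\BD}{\overline{\operatorname{BD}}}

\begin{document}
\title[Julia sets of postcritically finite endomorphisms]{On the measure and dimension of Julia sets of postcritically finite endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

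\begin{abstract}
We prove that the boundaries of the Julia sets of a postcritically finite endomorphism of $\PP^k(\CC)$ have Hausdorff dimension less than $2k$, and that almost every orbit of such a map is equidistributed with respect to one of finitely many physical measures.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This article is about the Lebesgue typical orbits of \emph{postcritically finite} endomorphisms of complex projective spaces, and about the size of their Julia sets. The results are Theorems \ref{t.A} and \ref{t.B} below. We first describe the setting and what is known about it.

\subsection{Postcritically finite endomorphisms and their Julia sets}

Let $f$ be a holomorphic endomorphism of $\PP^k=\PP^k(\CC)$ of algebraic degree $d\geq2$. It is \emph{postcritically finite} (PCF) if
$$P:=\bigcup_{n\geq1}f^n(\mathrm{Crit}(f))$$
is an algebraic set. Such maps arise, for instance, in Teichm\"uller theory \cite{Ko} and in the solution of polynomial equations by iteration \cite{DM,Cr}.

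Let $T$ be the Green current of $f$. The \emph{Julia sets} of $f$ are the totally invariant compact sets
$$J_q:=\supp T^q,\qquad 1\leq q\leq k.$$
They decrease with $q$. The largest is the complement of the Fatou set, and the smallest is the support of the measure of maximal entropy (see \cite{DS}).

For $k=1$, the measurable dynamics of PCF maps is classical. If the Julia set is the whole sphere, then $f$ has an absolutely continuous invariant probability \cite{GPS}. Otherwise the Julia set has zero area (see \cite{DH,Ly92}), and even Hausdorff dimension less than two \cite{Ur}. The proofs rest on the bounded distortion of conformal maps, which is not available in several variables.

For $k\geq2$, the theory has been mainly topological and algebraic. The Fatou set of a PCF map of $\PP^2$ was described by Forn{\ae}ss--Sibony \cite{FS}, Ueda \cite{Ue} and Rong \cite{Ro}, and its Julia sets were studied by Jonsson \cite{Jo} and Ji \cite{Ji20}. In higher dimension, after a partial result of Astorg \cite{As}, Sun and Zhao recently proved:

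\begin{theorem}[cf. Theorem 1 in \cite{SZ}]\label{t.SZ-Fatou}
Every Fatou component of a PCF endomorphism of $\PP^k$ is contained in the basin of a superattracting cycle.
\end{theorem}

Statements about Lebesgue measure were available for special classes. Among them are Latt\`es maps, which are the maps with $T^k$ absolutely continuous \cite{BD}, Axiom A maps such as those of \cite{Un}, and certain skew products near an attracting fiber \cite{Ji19}. To our knowledge, the two basic questions were open for general PCF maps, already when $k=2$:
\begin{itemize}
\item Can a nowhere dense Julia set have positive volume?
\item Is almost every orbit governed by one of finitely many physical measures, as Palis \cite{Pa} expects for typical dynamical systems?
\end{itemize}
Recall that an invariant probability $\nu$ is \emph{physical} if $\frac1n\sum_{i<n}\delta_{f^i(x)}\to\nu$ for a set of points $x$ of positive volume. Such points are called \emph{generic} for $\nu$.

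\subsection{Statement of the main results}

We answer both questions in every dimension, with no assumption on the singularities of $P$. We write $\HD$ for Hausdorff dimension and $\BD$ for upper box dimension, so that $\HD\leq\BD$.

\begin{theorem}\label{t.A}
Let $f$ be a PCF endomorphism of $\PP^k$. Then
$$\BD(\partial J_q)<2k\qquad\text{for all } 1\leq q\leq k.$$
In particular, a nowhere dense Julia set has zero volume. Moreover, either $J_k=\PP^k$ or $\BD(J_k)<2k$.
\end{theorem}

In this article, subvarieties are closed and irreducible. A subvariety $V\subset\PP^k$ is \emph{superattracting} if, for some $m\geq1$,
\begin{equation}\label{e.super}
f^m(V)=V\quad\text{and}\quad\dist(f^m(x),V)\leq\dist(x,V)^2\ \text{ for all $x$ near $V$.}
\end{equation}
Its \emph{basin} is the open set $\cB(V):=\{x:\dist(f^{mn}(x),V)\to0\}$. The extreme examples are superattracting periodic points and $\PP^k$ itself.

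\begin{theorem}\label{t.B}
Let $f$ be a PCF endomorphism of $\PP^k$. There are pairwise disjoint superattracting subvarieties $V_1,\dots,V_s$, permuted by $f$ and each fixed by an iterate $f^m$, such that:
\begin{itemize}
\item[(a)] the set $\cE:=\PP^k\setminus\bigcup_i\cB(V_i)$ satisfies $\BD(\cE)<2k$;
\item[(b)] each $V_i$ carries an $f^m$-invariant mixing probability $\nu_i$ equivalent to the volume of $V_i$, with real-analytic density on a dense Zariski open subset;
\item[(c)] Lebesgue almost every point of $\cB(V_i)$ is generic for $(f^m,\nu_i)$.
\end{itemize}
In particular, $f$ has finitely many physical measures, and almost every point of $\PP^k$ is generic for one of them. If $J_k=\PP^k$, then $f$ preserves a mixing probability equivalent to Lebesgue measure.
\end{theorem}

\begin{remark}
For $q<k$, the set $J_q$ can have interior without being everything. If $[F_0:F_1]$ is a Latt\`es map of $\PP^1$ of degree $d$, then $[F_0(x,y):F_1(x,y):z^d]$ is PCF. Its Fatou set contains $[0:0:1]$, and $J_1$ contains the basin of the line $\{z=0\}$.
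\end{remark}

\begin{remark}
By Theorem \ref{t.B}, if the basins of the superattracting cycles of a PCF map are dense, then they have full measure. Density is what is proved in \cite[Theorem 3.3]{Cr} for a map solving the sextic.
\end{remark}

\subsection{Outline of the proof of the main results}

The points over which the iterates of $f$ have unbounded ramification form an algebraic set. We normalize its components and repeat. This produces a finite family $\cV$ of subvarieties, which are superattracting by a theorem of Sun and Zhao. The $V_i$ are the minimal members of $\cV$. The construction also shows that, if a polynomial $g$ vanishes identically on no member of $\cV$, then the orders of vanishing of $g\circ f^n$ are bounded independently of $n$.

Our substitute for bounded distortion is the following observation. Up to a factor close to $1$, the density of the push-forward of the volume by $f^n$ is a sum of squared moduli of multivalued holomorphic functions. By Parseval's identity, if such a density is \emph{integrable} against a monomial weight, then its integral against the square root of the weight is at most a \emph{universal} constant times its mass. The bound on orders of vanishing thus prevents the iterated volume from concentrating on $\{g=0\}$, uniformly in time. We never have to follow the shapes of the preimages of a ball.

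Suppose now that the volume which has not come close to $\bigcup V_i$ at time $n$ does not decay exponentially. After normalization, it converges along a subsequence to a measure which, by plurisubharmonicity, must charge a subvariety containing no member of $\cV$. This contradicts non-concentration. Exponential decay gives $\BD(\cE)<2k$ by a covering argument.

On each $V_i$, the same estimate makes the transfer operator almost periodic, and a cohomological computation shows that its iterates converge. To pass from $V_i$ to its basin, we correct an orbit step by step into an orbit of $V_i$. Each correction loses an exponential factor, but the distance to $V_i$ decays doubly exponentially. The resulting holonomy is bi-Lipschitz, so it respects null sets.

\subsection{Organization of the article}

Section \ref{s.prelim} constructs $\cV$ and describes the push-forwards of the volume. Section \ref{s.dim} proves Theorem \ref{t.B}(a), and Section \ref{s.phys} proves (b) and (c). In Section \ref{s.julia} we locate the Julia sets and complete the proofs of both theorems.

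\section{Preliminaries}\label{s.prelim}

From now on $f$ is PCF. Replacing $f$ by an iterate changes neither $P$ nor the Julia sets. We do so freely, and return to the original map at the end of Section \ref{s.julia}. Distances in $\PP^k$ refer to the Fubini--Study form $\omega$, and ``psh'' means plurisubharmonic.

\subsection{The Green function and inverse branches}

Let $F$ be a homogeneous lift of $f$ to $\CC^{k+1}$ and let $G:=\lim d^{-n}\log\|F^n\|$. This is a continuous psh function on $\CC^{k+1}\setminus\{0\}$ with
$$G\circ F=d\cdot G,\qquad G(\lambda\zeta)=G(\zeta)+\log|\lambda|,\qquad G=\log\|\cdot\|+O(1).$$
Its compositions with local holomorphic sections are local potentials of $T$ (see \cite{DS}). We use Ueda's normality theorem \cite[Theorem 2.1]{Ue} in the following form.

\begin{lemma}\label{l.ueda}
Let $B\subset\CC^r$ be a ball of radius $\delta$, and let $\zeta:B\to\CC^{k+1}\setminus\{0\}$ be holomorphic with $|\log\|\zeta\||\leq C_0$. Let $\gamma:B\to\PP^k$ be holomorphic with $f^n\circ\gamma=[\zeta]$. Then $\gamma$ has a holomorphic lift $\Gamma$ with $F^n\circ\Gamma=\zeta$, unique up to a $d^n$-th root of unity. Moreover $|\log\|\Gamma\||\leq C$, and $\gamma$ is $(C/\delta)$-Lipschitz on the ball of half the radius, where $C$ depends only on $F$ and $C_0$.
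\end{lemma}

\begin{proof}
Take any lift and multiply it by a $d^n$-th root of the appropriate nonvanishing function. Then $G\circ\Gamma=d^{-n}G\circ\zeta$ is bounded, and the Cauchy estimates give the last assertion.
\end{proof}

\subsection{Orders of vanishing}\label{ss.orders}

For a holomorphic function $u$ near a point $z$ of a projective variety, put
$$\ord_zu:=\sup\{a\geq0:\ |u(z')|=O(\dist(z',z)^a)\text{ as }z'\to z\}.$$
At smooth points this is the usual order. The definition extends to sections of line bundles, in particular to pull-backs of homogeneous polynomials. We need three properties.
\begin{itemize}
\item[(O1)] If $\psi$ is holomorphic, then $\ord_z(u\circ\psi)\geq\ord_{\psi(z)}u$.
\item[(O2)] If $\psi$ is a finite map between normal varieties of the same dimension, with local degree $\deg_z\psi$ at $z$, then $\ord_z(u\circ\psi)\leq\deg_z\psi\cdot\ord_{\psi(z)}u$.
\item[(O3)] A nonzero section of a line bundle on an irreducible projective variety has bounded orders of vanishing.
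\end{itemize}
Indeed, (O1) holds because $\psi$ is locally Lipschitz, and (O3) follows from (O1) applied to a resolution of singularities. For (O2), let $D=\deg_z\psi$. Each coordinate function vanishing at $z$ satisfies a monic equation of degree $D$ whose other coefficients are holomorphic on the target and vanish at $\psi(z)$. Hence $\dist(z',z)\leq C\dist(\psi(z'),\psi(z))^{1/D}$, and (O2) follows because $\psi$ is open.

We also recall that the local degrees of such maps are upper semicontinuous and multiplicative under composition.

\subsection{Points of unbounded ramification}

A \emph{model} consists of a normal irreducible projective variety $N$, a finite surjective map $\varphi:N\to N$ and a finite map $\iota:N\to\PP^k$ such that:
\begin{itemize}
\item $\iota\circ\varphi=f\circ\iota$;
\item there is a proper algebraic subset $P_N\supset\mathrm{Sing}(N)$ such that every $\varphi^n$ is an unramified covering over $N\setminus P_N$.
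\end{itemize}
The first example is $(\PP^k,f,\mathrm{id})$. Following Ueda \cite{Ue}, we consider
$$D(x):=\sup\{\deg_y\varphi^n:\ n\geq0,\ \varphi^n(y)=x\},\qquad R(N):=\{D=\infty\}.$$
The set $R(N)$ does not change when $\varphi$ is replaced by an iterate.

The first step in the proof of the next lemma is a form of \cite[Lemma 3.8]{Ue}. Versions of item (c) appear in \cite[\S2.3]{SZ} and \cite{DLTW}.

\begin{lemma}\label{l.strata}
Let $(N,\varphi,\iota)$ be a model.
\begin{itemize}
\item[(a)] $R(N)$ is a proper algebraic subset, and $D$ is bounded outside it.
\item[(b)] $\varphi$ permutes the irreducible components of $R(N)$. If it fixes each of them, then $\deg_z\varphi\geq2$ for all $z\in R(N)$.
\item[(c)] Every subvariety $Z\subset N$ with $\varphi(Z)=Z$ has a smooth dense Zariski open subset over which every $\varphi^n|_Z$ is an unramified covering of complex manifolds.
\end{itemize}
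\end{lemma}

\begin{proof}
Fix a finite algebraic Whitney stratification of $N$ with connected strata, such that $P_N$ is a union of strata (see \cite[Part I, Chapter 1]{GM}). Let $x$ belong to a stratum $\Sigma$. Embed a neighborhood of $x$ in an affine space, and write $B(x',\rho)$ for the trace on $N$ of a Euclidean ball.

There is $\rho>0$ such that, for all $x'\in\Sigma$ near $x$, all spheres of center $x'$ and radius at most $\rho$ are transverse to all strata. Otherwise there would be secants, joining points of $\Sigma$ to points of a stratum and shrinking to $x$, which are orthogonal to that stratum. This violates Whitney's condition (b).

By Thom's first isotopy lemma, $B(x',\rho)$ is connected, and for $0<\rho'<\rho$ the inclusion of $B(x',\rho')\setminus P_N$ in $B(x',\rho)\setminus P_N$ is a homotopy equivalence. Now $\varphi^n$ is a covering outside $P_N$, and a nowhere dense analytic set does not disconnect a connected normal space. So the components of $\varphi^{-n}(B(x',\rho'))$ correspond bijectively to those of $\varphi^{-n}(B(x',\rho))$. Each component maps onto the corresponding ball. Letting $\rho'\to0$, we find that each component of $\varphi^{-n}(B(x',\rho))$ contains exactly one preimage of $x'$.

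For $x'\in\Sigma$ near $x$, each of these components also contains a preimage of $x$, and the same is true with $x$ and $x'$ exchanged. So $x$ and $x'$ have the same number of preimages. Each component of $\varphi^{-n}(B(x,\rho))$ therefore contains exactly one preimage of each, and these two preimages have the same local degree. This has two consequences. First,
$$D_n(x):=\max\{\deg_y\varphi^n:\varphi^n(y)=x\}$$
is constant on each stratum. Second, $\varphi^n:\varphi^{-n}(\Sigma)\to\Sigma$ is a topological covering. Its local sections are continuous with analytic graph, hence holomorphic.

(a) The function $D=\sup D_n$ is constant on each stratum, and equals $1$ outside $P_N$. Since $D_n$ is upper semicontinuous, $R(N)$ contains the closure of each of its strata.

(c) Let $\Sigma$ be the stratum containing the generic point of $Z$, and let $Z^\circ:=Z_{\mathrm{reg}}\cap\Sigma$. Then $\varphi^{-n}(Z^\circ)\to Z^\circ$ is a holomorphic covering. For dimension reasons, $Z\cap\varphi^{-n}(Z^\circ)$ is a union of components of $\varphi^{-n}(Z^\circ)$.

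(b) Clearly $\varphi(R(N))\subset R(N)$. Since fibers are finite, each point of $R(N)$ has a preimage in $R(N)$. So each component is the image of a component, and $\varphi$ permutes the components. Suppose that all are fixed, and that $\deg_z\varphi=1$ at the generic point of a component $Z$. Choose $x\in Z$ outside the other components and outside the countably many proper algebraic subsets $\varphi^n(\{z\in Z:\deg_z\varphi\geq2\})$. An orbit ending at $x$ accumulates a bounded local degree until it enters $R(N)$, by (a). From then on it stays in $Z$ and is unramified. Thus $D(x)<\infty$, which is absurd. Upper semicontinuity completes the proof.
\end{proof}

\subsection{Superattracting subvarieties}

We use the following theorem of Sun and Zhao.

\begin{theorem}[cf. Theorem 2 in \cite{SZ}]\label{t.core}
Let $p$ be a periodic point of a PCF endomorphism $f$ of $\PP^k$. There are a subvariety $W\ni p$, smooth at $p$, and an iterate $f^m$ fixing $p$ and $W$, such that $f^m$ induces an automorphism of the germ $(W,p)$ and the ideal sheaf of $W$ satisfies $(f^m)^*\mathcal I_W\subset\mathcal I_W^2$.
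\end{theorem}

The variety $W$ is called the \emph{algebraic core} of $p$. By the {\L}ojasiewicz inequality, it satisfies \eqref{e.super} for a further iterate, so it is superattracting.

We also use Fakhruddin's theorem \cite[Theorem 5.1]{Fa}: if $\varphi$ is a surjective endomorphism of a projective variety and $\varphi^*\mathcal L\simeq\mathcal L^{\otimes d}$, with $\mathcal L$ ample and $d\geq2$, then the periodic points are Zariski dense. It applies to the invariant subvarieties of a model, with $\mathcal L=\iota^*\mathcal O(1)$.

\begin{lemma}\label{l.branch}
Let $V$ satisfy \eqref{e.super} with $m=1$, let $p\in V$ be a fixed point, and let $\beta$ be an invariant irreducible component of the germ $(V,p)$. Then $\beta$ contains every smooth germ $\xi$ at $p$ on which $f$ induces an automorphism.
\end{lemma}

\begin{proof}
Let $u$ be holomorphic near $p$ and vanish on $\beta$. Fix $n$. For generic $z\in\beta$ near $p$, the variety $V$ coincides with $\beta$ near $f^n(z)$. So for $x$ near $z$,
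$$|u(f^n(x))|\leq C\dist(f^n(x),V)\leq C\dist(x,z)^{2^n}.$$
By upper semicontinuity of the order, $\ord_p(u\circ f^n)\geq2^n$. Since $f^n$ is an automorphism of $\xi$, the restriction $u|_\xi$ has order at least $2^n$ for all $n$. Hence $u|_\xi=0$.
\end{proof}

\begin{lemma}\label{l.child}
Let $(N,\varphi,\iota)$ be a model such that $V:=\iota(N)$ is superattracting.
\begin{itemize}
\item[(a)] If $W\subsetneq V$ is superattracting, then every periodic subvariety of $\iota^{-1}(W)$ lies in $R(N)$. In particular $R(N)\neq\emptyset$.
\item[(b)] If $Z$ is an irreducible component of $R(N)$, then $\iota(Z)$ is superattracting.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $W$ satisfies \eqref{e.super} with $m=1$. Let $g$ be a homogeneous polynomial vanishing on $W$ but not identically on $V$. For $z\in\iota^{-1}(W)$, properties (O1)--(O3) give
$$2^n\leq\ord_z(g\circ f^n\circ\iota)=\ord_z(g\circ\iota\circ\varphi^n)\leq C\deg_z\varphi^n.$$
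This proves the first assertion. For the second, note that $\varphi$ acts on the finite set of top-dimensional components of $\iota^{-1}(W)$, so one of them is periodic.

(b) We may assume that $\varphi$ fixes the components of $R(N)$. Choose a periodic point $z$ in the open subset of $Z$ given by Lemma \ref{l.strata}(c), outside the other components of $R(N)$, and such that $\iota|_Z$ is an immersion at $z$. Let $W$ be the algebraic core of $p:=\iota(z)$. Pass to an iterate which fixes $z$ and for which $V$ and $W$ satisfy \eqref{e.super} with $m=1$.

The germ $\iota(Z,z)$ is smooth and $f$ induces an automorphism of it. So $\iota(Z)\subset W$ by Lemma \ref{l.branch}. It remains to show that $\dim W\leq\dim Z$.

By the same lemma, $(W,p)$ is contained in the invariant branch $\iota(N,z)$ of $V$. Moreover $W\neq V$. Otherwise $f$ would be an automorphism of the smooth germ $(V,p)$, and $\iota\circ\varphi=f\circ\iota$ would give $\deg_z\varphi=1$, against Lemma \ref{l.strata}(b).

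Thus $\iota^{-1}(W)$ has components of dimension $\dim W$ through $z$. The map $\varphi$ acts on the finite set of these components, so one of them is periodic. By (a) it lies in $R(N)$. Since it contains $z$, it lies in $Z$.
\end{proof}

\subsection{The attractors and the exceptional set}\label{ss.tree}

We build a tree of models with root $(\PP^k,f,\mathrm{id})$. The \emph{children} of a model $N$ are the normalizations of the irreducible components of $R(N)$, with the induced maps. After passing to an iterate, they are models by Lemma \ref{l.strata}. Dimensions decrease, so the tree is finite and one iterate of $f$ serves for all of it. Let
$$\cV:=\{\iota(N):\ N\text{ is a model in the tree}\}.$$
By Lemma \ref{l.child}(b) and induction, all members of $\cV$ are superattracting. Passing to an iterate for the last time, we find $0<\rho_0<1$ such that every $V\in\cV$ satisfies $f(V)=V$ and
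\begin{equation}\label{e.trap}
\dist(f(x),V)\leq\dist(x,V)^2\qquad\text{whenever }\dist(x,V)\leq\rho_0.
\end{equation}

We call the minimal members $V_1,\dots,V_s$ of $\cV$ the \emph{attractors}. We put
$$\cA:=V_1\cup\dots\cup V_s,\qquad\cE:=\PP^k\setminus\bigcup_i\cB(V_i),$$
and call the compact invariant set $\cE$ the \emph{exceptional set}.

\begin{proposition}\label{p.tree}
The following properties hold.
\begin{itemize}
\item[(a)] The attractors are pairwise disjoint.
\item[(b)] On the normalization of an attractor, the local degrees of the iterates of the induced map are uniformly bounded.
\item[(c)] If a homogeneous polynomial $g$ vanishes identically on no member of $\cV$, then
$$\sup\{\ord_x(g\circ f^n):\ x\in\PP^k,\ n\geq0\}<\infty.$$
\end{itemize}
\end{proposition}

\begin{proof}
Let $V=\iota(N)$ be an attractor. By minimality $N$ has no children, so $R(N)=\emptyset$ and $D$ is bounded on $N$. The map $\iota$ factors through a finite equivariant map onto the normalization of $V$. Multiplicativity of local degrees gives (b).

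By Lemma \ref{l.child}(a), an attractor contains no smaller superattracting subvariety. If two attractors meet, their intersection is a forward invariant algebraic set, so it contains a periodic point $p$. Each of them has a periodic branch at $p$. By Lemma \ref{l.branch}, both contain the algebraic core of $p$, so both are equal to it. This proves (a).

For (c), we show by induction from the leaves that $\ord_z(g\circ\iota\circ\varphi^n)$ is bounded, over all $z\in N$ and $n\geq0$, for each model $N$ of the tree. Let $\ell$ be the first time at which $\varphi^\ell(z)\in R(N)$, or $\ell=n$ if this does not happen before time $n$. By Lemma \ref{l.strata}(a), $\deg_z\varphi^\ell$ is at most a constant $C$. So (O2) gives
$$\ord_z(g\circ\iota\circ\varphi^n)\leq C\ord_{\varphi^\ell(z)}(g\circ\iota\circ\varphi^{n-\ell}).$$
If $\ell=n$, the right side is bounded by (O3). Otherwise $\varphi^\ell(z)$ is the image of a point of a child of $N$, and the right side is bounded by (O1) and the induction hypothesis.
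\end{proof}

\subsection{Push-forwards of the volume}\label{ss.push}

Let $V\in\cV$ have dimension $r\geq1$. Let $U$ be the largest smooth Zariski open subset of $V$ over which every $f^n|_V$ is an unramified covering of complex manifolds. It is dense by Lemma \ref{l.strata}(c), and $V\cap f^{-1}(U)\subset U$ by maximality. For $V=\PP^k$ we have $U=\PP^k\setminus P$.

Let $Q$ be a homogeneous polynomial of degree $a\geq0$, not identically zero on $V$. We define an absolutely continuous measure $v^Q$ on $V$ by the density
\begin{equation}\label{e.vQ}
|Q(\zeta)|^2\,\|\zeta\wedge\partial_1\zeta\wedge\dots\wedge\partial_r\zeta\|^2\,e^{-2(a+r+1)G(\zeta)},
\end{equation}
where $\zeta$ is any holomorphic lift of a local parametrization of $V_{\mathrm{reg}}$. This expression does not depend on the lift. We always scale $Q$ so that $v^Q$ is a probability. When $Q$ is constant, $v^Q$ is the volume $\omega^r|_V$ times a positive continuous function.

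Given a dense Zariski open set $U'\subset U$, Hironaka's theorem provides a \emph{resolution adapted to $U'$}. This is a birational morphism $\sigma:Y\to V$ from a projective manifold, which is an isomorphism over $U'$, such that $E:=Y\setminus\sigma^{-1}(U')$ is a simple normal crossing divisor. We identify absolutely continuous measures on $V$ and on $Y$. The \emph{strata} of $Y$ are the connected components of the sets of points lying on exactly $l$ components of $E$, for $0\leq l\leq r$.

A \emph{chart} is a unit polydisc $\Delta\subset Y$ with coordinates $(w,z)\in\CC^l\times\CC^{r-l}$, in which $E=\{w_1\cdots w_l=0\}$. We require that the coordinates, and a holomorphic lift $\zeta$ of $\sigma$, be defined near $\overline\Delta$. Every point of $Y$ is the center of arbitrarily small charts.

Near a point of $\Delta\setminus E$, consider all holomorphic maps $\gamma$ into $V$ with $f^n\circ\gamma=\sigma$. Choose for each a lift $\Gamma$ with $F^n\circ\Gamma=\zeta$. By \eqref{e.vQ}, the density of $f^n_*v^Q$ is $\kappa_nh_n$, where
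\begin{equation}\label{e.hn}
h_n:=\sum_\gamma|Q(\Gamma)|^2\,\|\Gamma\wedge\partial_1\Gamma\wedge\dots\wedge\partial_r\Gamma\|^2
\end{equation}
and $\kappa_n:=\exp(-2(a+r+1)d^{-n}G(\zeta))$. Note that $\kappa_n\to1$ uniformly on $\Delta$, and that $\log h_n$ is psh on $\Delta\setminus E$.

There are finitely many possible germs $\Gamma$, and analytic continuation in $\Delta\setminus E$ permutes them. So they become single-valued after a substitution $w_i=t_i^{b}$, for some integer $b=b(n)$. We expand in Laurent series in $t$ and apply Parseval's identity. The mean of $h_n(\cdot,z)$ on the torus $\{|w_i|=\rho_i,\ 1\leq i\leq l\}$ is then
\begin{equation}\label{e.parseval}
\sum_{\alpha\in(\frac1b\mathbb Z)^l}c_\alpha(z)\,\rho_1^{2\alpha_1}\cdots\rho_l^{2\alpha_l},
\end{equation}
where each $c_\alpha$ is a finite sum of squared moduli of holomorphic functions.

\begin{lemma}\label{l.parseval}
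Let $\varepsilon_1,\dots,\varepsilon_l\geq0$. The inequality
\begin{equation}\label{e.weight}
\int_\Delta h_n\prod_i|w_i|^{-\varepsilon_i}\leq2^l\int_\Delta h_n
\end{equation}
holds in each of the following cases:
\begin{itemize}
\item[(a)] $h_n\prod_i|w_i|^{-2\varepsilon_i}$ is integrable on $\Delta$;
\item[(b)] $V$ is an attractor and all $\varepsilon_i\leq1/D!$, where $D$ is the bound of Proposition \ref{p.tree}(b).
\end{itemize}
\end{lemma}

\begin{proof}
If $\alpha>-1$ and $0\leq\varepsilon\leq\alpha+1$, then
$$\int_0^1\rho^{2\alpha+1-\varepsilon}\,d\rho\leq2\int_0^1\rho^{2\alpha+1}\,d\rho.$$
All terms of \eqref{e.parseval} are nonnegative. Since $h_n$ is integrable, $\alpha_i>-1$ whenever $c_\alpha\not\equiv0$. So it suffices to show that $\alpha_i+1\geq\varepsilon_i$ for these $\alpha$. In case (a), this is forced by the integrability assumption.

In case (b), it suffices to show that we can take $b=D!$. The map $\sigma$ factors through the normalization of $V$. So the monodromy of the branches $\gamma$ along a small loop around $\{w_i=0\}$ has cycles of length at most $D$. After the substitution $w_i=t_i^{D!}$, each $\gamma$ is thus single-valued, and the monodromy can only multiply $\Gamma$ by a $d^n$-th root of unity. The $d^n$-th powers of the coordinates of $\Gamma$ are single-valued and bounded, so they extend holomorphically to the polydisc. One of them does not vanish at the origin, because $\|\Gamma\|$ is bounded below. The corresponding coordinate of $\Gamma$ has trivial monodromy, and hence so does $\Gamma$.
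\end{proof}

\section{The exceptional set $\cE$ has dimension $<2k$}\label{s.dim}

In this section we apply Subsection \ref{ss.push} to $V=\PP^k$ with $Q$ constant, and write $v_n:=f^n_*v^Q$. Thus $v_0$ is comparable to Lebesgue measure. For a nonempty union $A$ of members of $\cV$, put
$$O_A:=\{x:\dist(x,A)<\rho_0\},\qquad e_n(A):=v_n(\PP^k\setminus O_A).$$
By \eqref{e.trap}, $O_A$ is forward invariant, so $e_n(A)$ is nonincreasing in $n$. Let $\cB(A):=\bigcup_nf^{-n}(O_A)$. We say that $A$ is \emph{absorbing} if $e_n(A)$ tends to zero exponentially fast. Theorem \ref{t.B}(a) will follow from:

\begin{theorem}\label{t.escape}
The union $\cA$ of the attractors is absorbing.
\end{theorem}

The proof opposes two lemmas. The first says that the measures $v_n$ do not concentrate on certain hypersurfaces, even relative to their local mass. For a homogeneous polynomial $g$, write $|g|([\zeta]):=|g(\zeta)|/\|\zeta\|^{\deg g}$.

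\begin{lemma}\label{l.nonconc}
Let $g$ be a homogeneous polynomial vanishing identically on no member of $\cV$. There is $\varepsilon>0$ such that, for every compact set $K$ and open set $O\supset K$ in $\PP^k$, there is a constant $C$ with
$$\int_K|g|^{-\varepsilon}\,dv_n\leq C\,v_n(O)\qquad\text{for all }n\geq0.$$
\end{lemma}

\begin{proof}
Let $M\geq1$ be a bound as in Proposition \ref{p.tree}(c), and let $0<\varepsilon<1/M$. By the Weierstrass preparation theorem, if a holomorphic function $u$ has order at most $M$ at a point, then $|u|^{-2\varepsilon}$ is integrable near that point. So for each $n$,
$$\int|g|^{-2\varepsilon}\,dv_n=\int(|g|\circ f^n)^{-2\varepsilon}\,dv_0<\infty.$$

Take a resolution adapted to $\PP^k\setminus(P\cup\{g=0\})$. Cover $\sigma^{-1}(K)$ by finitely many charts contained in $\sigma^{-1}(O)$. In each chart, $|g|\circ\sigma$ is comparable to a monomial $\prod|w_i|^{m_i}$. Lemma \ref{l.parseval}(a) applies with $\varepsilon_i=\varepsilon m_i$, and we sum \eqref{e.weight} over the charts.
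\end{proof}

The second lemma describes the limits of multiples of $v_n$.

\begin{lemma}\label{l.limit}
Let $O\subset\PP^k$ be Zariski open. Suppose that $n_j\to\infty$, $a_j>0$, and that $a_jv_{n_j}$ converges vaguely on $O$ to a nonzero Radon measure $\lambda$. Then there is a subvariety $W\subset\PP^k$ such that
$$\lambda(W\cap O)>0\qquad\text{and}\qquad W\cap O\subset\supp\lambda.$$
\end{lemma}

\begin{proof}
Take a resolution adapted to $\PP^k\setminus P$. Along a subsequence, the lifted measures converge vaguely on $\sigma^{-1}(O)$ to a measure $\widetilde\lambda$ with $\sigma_*\widetilde\lambda=\lambda$. Choose a stratum $\Sigma$ of $Y$ such that $\Sigma^\circ:=\Sigma\cap\sigma^{-1}(O)$ has positive measure. We claim that $\widetilde\lambda|_{\Sigma^\circ}$ has full support in $\Sigma^\circ$. The lemma then holds with $W:=\sigma(\overline\Sigma)$.

The claim is clear if $\Sigma$ is a point. Otherwise, take a chart centered on $\Sigma^\circ$ and relatively compact in $\sigma^{-1}(O)$, so that $\Sigma=\{w=0\}$. For $0<\delta<1$, consider the marginal densities
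$$H_{j,\delta}(z):=a_j\int_{\{\max|w_i|<\delta\}}h_{n_j}(w,z)\,d\mathrm{Leb}(w),$$
with no integration if $l=0$. By \eqref{e.parseval}, each is an integrable series of squared moduli of holomorphic functions, so $\log H_{j,\delta}$ is psh. Their integrals are bounded. By the sub-mean inequality, they are locally uniformly bounded.

By compactness of psh functions, a subsequence of $H_{j,\delta}$ converges in $L^1_{\mathrm{loc}}$ to $e^{\psi_\delta}$, where $\psi_\delta$ is psh or identically $-\infty$. For all but countably many $\delta$, the function $e^{\psi_\delta}$ is the density of the $z$-marginal of $\widetilde\lambda$ restricted to $\{\max|w_i|<\delta\}$. As $\delta\downarrow0$ along such values, $\psi_\delta$ decreases to a function $\psi$ which is psh or identically $-\infty$, and $e^\psi$ is the density of $\widetilde\lambda|_\Sigma$.

So near each point of $\Sigma^\circ$, the measure $\widetilde\lambda|_{\Sigma^\circ}$ is either zero or has full support. Since $\Sigma^\circ$ is connected, the claim follows.
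\end{proof}

\begin{proof}[Proof of Theorem \ref{t.escape}]
We first record two consequences of \eqref{e.trap}. Let $A$ be a union of members of $\cV$, and let $K$ be a compact set disjoint from $A$. For large $\ell$ we have $f^\ell(O_A)\cap K=\emptyset$, and so
\begin{equation}\label{e.K1}
v_n(K)\leq e_{n-\ell}(A)\qquad\text{for }n\geq\ell.
\end{equation}
If moreover $K\subset\cB(A)$, then $f^\ell(K)\subset O_A$ for large $\ell$, and so
\begin{equation}\label{e.K2}
v_n(K)\leq e_{n-\ell}(A)-e_{n+\ell}(A)\qquad\text{for }n\geq\ell.
\end{equation}

The whole space is absorbing. Let $A$ be minimal among the absorbing unions of members of $\cV$ which contain $\cA$, and suppose that $A\neq\cA$. Then some irreducible component $V$ of $A$ is a non-minimal member of $\cV$. Let $A'$ be the union of all members of $\cV$ contained in $A$, other than $V$. Then
$$\cA\subset A'\subsetneq A,\qquad A=A'\cup V,\qquad A'\cap V\neq\emptyset.$$
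In particular $A'$ is not absorbing. Writing $e_n:=e_n(A')$, this means that $\limsup\frac1n\log e_n=0$.

We choose times at which $e_n$ is nearly stationary. Given $j\geq1$, take a large $t$ with $e_t\geq\exp(-t/j^2)$. The interval $[t/2,t]$ contains at least $t/(8j)$ consecutive blocks of length $2j$. The midpoint $n_j$ of one of them satisfies
\begin{equation}\label{e.times}
\frac{e_{n_j+j}}{e_{n_j-j}}\geq\exp(-8/j),\qquad e_{n_j}\geq\exp(-2n_j/j^2).
\end{equation}

Let $O:=\PP^k\setminus A'$ and $\lambda_j:=v_{n_j}/e_{n_j}$. By \eqref{e.K1} for $A'$ and \eqref{e.times}, the measures $\lambda_j$ are locally uniformly bounded on $O$. Let $\lambda$ be a vague limit of a subsequence. It is nonzero, since each $\lambda_j$ gives mass $1$ to the compact set $\PP^k\setminus O_{A'}$.

By \eqref{e.K2} for $A'$ and the first inequality in \eqref{e.times}, $\lambda$ vanishes on $\cB(A')\setminus A'$. Since $A$ is absorbing, \eqref{e.K1} for $A$ and the second inequality in \eqref{e.times} show that $\lambda$ vanishes outside $A$. So $\lambda$ is supported in the compact set $V\setminus\cB(A')$.

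Let $W$ be given by Lemma \ref{l.limit}. Since $W\cap O$ is dense in $W$, we have $W\subset V\setminus\cB(A')$. Every member of $\cV$ contained in $V$ meets $A'$, so $W$ contains no member of $\cV$. Hence there is a homogeneous polynomial $g$ which vanishes on $W$ and vanishes identically on no member of $\cV$.

By Lemma \ref{l.nonconc}, the integrals of $|g|^{-\varepsilon}$ against $\lambda_j$ are bounded on each compact subset of $O$. So $|g|^{-\varepsilon}$ is locally $\lambda$-integrable on $O$, and $\lambda(W\cap O)=0$. This contradicts the choice of $W$. Therefore $A=\cA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}(a)]
We may assume that $\cE\neq\emptyset$. By \eqref{e.trap}, $\overline{O_\cA}$ is contained in $\cB(\cA)$, so its distance $c$ to $\cE$ is positive. Let $L\geq2$ be a Lipschitz constant of $f$. If $\dist(x,\cE)<cL^{-n}$, then $f^n(x)\notin O_\cA$.

By Theorem \ref{t.escape}, the $cL^{-n}$-neighborhood of $\cE$ therefore has volume at most $CL^{-\theta n}$, for some $\theta>0$. A maximal $cL^{-n}$-separated subset of $\cE$ then has at most $C'L^{(2k-\theta)n}$ points, and the balls of radius $cL^{-n}$ around them cover $\cE$. Hence $\BD(\cE)\leq2k-\theta$.
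\end{proof}

\section{Each attractor carries a physical measure}\label{s.phys}

Let $V$ be an attractor of dimension $r$. Items (b) and (c) of Theorem \ref{t.B} are obvious for $r=0$, so we assume $r\geq1$.

\subsection{The invariant measure}

The next proof combines almost periodicity of the transfer operator, as in Lyubich \cite{Ly83}, with a cohomological estimate in the style of Dinh and Sibony \cite{DS}.

\begin{proposition}\label{p.acip}
There is an invariant probability $\nu$ on $V$, equivalent to the volume of $V$ and with real-analytic density on $U$, such that $f^n_*\mu\to\nu$ in total variation for every absolutely continuous probability $\mu$ on $V$. In particular, $\nu$ is mixing.
\end{proposition}

\begin{proof}
Let $L^1$ be the space of absolutely continuous signed measures on $V$, on which $f_*$ has norm at most $1$. The functions $|Q|^2e^{-2(\deg Q)G}$ are continuous on $V$. They separate points, include the positive constants, and are closed under products. By the Stone--Weierstrass theorem, the measures $v^Q$ span a dense subspace of $L^1$.

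Take a resolution adapted to $U$. Call a probability on $U$ \emph{log-psh} if its density in local holomorphic coordinates is $e^\psi$ with $\psi$ psh. This class is preserved by averages, and by $f_*$ because $V\cap f^{-1}(U)\subset U$.

\smallskip
\emph{Step 1: compactness.} In each chart, the functions $h_n$ of \eqref{e.hn} have bounded integrals, so they are locally uniformly bounded off $E$. Locally $h_n=\sum|u_i|^2$ with $u_i$ holomorphic. By the Cauchy--Schwarz inequality and Montel's theorem, the functions $\sum u_i(x)\overline{u_i(y)}$ form a normal family in $(x,\bar y)$. So any subsequence of $h_n$ has a further subsequence converging locally uniformly off $E$ to a real-analytic function. By Lemma \ref{l.parseval}(b), the mass of $h_n$ near $E$ is uniformly small.

Hence $(f^n_*v^Q)_n$ is relatively compact in $L^1$. Since $U$ is connected, its limit points are log-psh probabilities, and their densities are real-analytic on $U$.

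\smallskip
\emph{Step 2: if $\alpha,\beta$ are log-psh probabilities, and $f^{n_j}_*\alpha\to\alpha$ and $f^{n_j}_*\beta\to\beta$ for some $n_j\to\infty$, then $\alpha=\beta$.}

Let $e^\psi$ be the density of $\alpha$ in a chart. The sub-mean inequality gives $e^\psi\leq C|w_1\cdots w_l|^{-2}$ near the center, so $\psi+\log|w_1\cdots w_l|^2$ extends across $E$ as a psh function. Thus the current $dd^c\psi$, which is globally defined on $U$, extends to a closed positive current $S_\alpha$ on $Y$. Define $S_\beta$ in the same way.

For real $c$, the norm of $f^n_*(\alpha-c\beta)$ is nonincreasing in $n$. By the hypothesis it is constant. So the density of $\alpha-c\beta$ does not change sign on almost every fiber of $f^n|_V$. Letting $c$ range over the rationals, we see that $d\alpha/d\beta$ is constant on almost every fiber. In other words, the functions
$$u_n:=\log\frac{d(f^n_*\alpha)}{d(f^n_*\beta)}\in L^1_{\mathrm{loc}}(U)$$
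satisfy $u_0=u_n\circ f^n$ almost everywhere.

Let $\Phi$ be a real test form of bidegree $(r-1,r-1)$ on $U$, so that $-C\omega^{r-1}\leq\Phi\leq C\omega^{r-1}$. The map $f^n|_V$ has degree $d^{rn}$, and $(f^n\circ\sigma)^*\omega$ is cohomologous to $d^n\sigma^*\omega$ on $Y$. Therefore
\begin{align*}
|\langle dd^cu_n,\Phi\rangle|&=d^{-rn}\,|\langle S_\alpha-S_\beta,(f^n|_V)^*\Phi\rangle|\\
&\leq Cd^{-rn}\int_Y(S_\alpha+S_\beta)\wedge(f^n\circ\sigma)^*\omega^{r-1}=C'd^{-n}.
\end{align*}
By compactness of psh functions, $u_{n_j}\to u_0$ in $L^1_{\mathrm{loc}}(U)$. So $u_0$ is pluriharmonic on $U$.

The same argument for the pair $((\alpha+\beta)/2,\beta)$ shows that $\log(1+e^{u_0})$ is pluriharmonic. Since $t\mapsto\log(1+e^t)$ has positive second derivative, $du_0\wedge d^cu_0=0$. So $u_0$ is constant, and $\alpha=\beta$.

\smallskip
\emph{Step 3: conclusion.} Given $Q$ and $Q'$, choose $\ell_j$ such that $f^{\ell_j}_*v^Q\to\alpha$, $f^{\ell_j}_*v^{Q'}\to\beta$ and $n_j:=\ell_{j+1}-\ell_j\to\infty$. Since $f_*$ has norm at most $1$, the hypothesis of Step 2 holds, and $\alpha=\beta$. So the nonincreasing sequence $\|f^n_*(v^Q-v^{Q'})\|$ tends to $0$.

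By density, $f^n_*\mu\to0$ for every $\mu\in L^1$ of total mass zero. Taking $\mu=f_*v^Q-v^Q$ gives $f_*\alpha=\alpha$. A psh function is finite almost everywhere, so $\nu:=\alpha$ has all the required properties.
\end{proof}

\subsection{Typical points of the basin}

\begin{proposition}\label{p.physical}
Lebesgue almost every point of $\cB(V)$ is generic for $\nu$.
\end{proposition}

For $r=k$ this is Birkhoff's theorem, so let $r<k$. Let $\pi:\PP^k\dashrightarrow\PP^r$ be a linear projection whose center misses $V$. It is induced by a linear map $\Pi$ such that $\|\Pi\zeta\|$ is comparable to $\|\zeta\|$ for $[\zeta]$ near $V$. Choose a hypersurface $H\subset\PP^r$ such that $V\setminus\pi^{-1}(H)$ lies in $U$ and is an unramified covering of $\PP^r\setminus H$. Then every $\pi\circ f^n|_V$ is an unramified covering over $\PP^r\setminus H$.

There are constants $C_1$ and $M$ such that the following hold for all small $\delta>0$.
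\begin{itemize}
\item[(P1)] If $\dist(a,H)\geq2\delta$ and $n\geq0$, then each inverse branch of $\pi\circ f^n|_V$ over $B(a,2\delta)$ is $(C_1/\delta)$-Lipschitz on $B(a,\delta)$.
\item[(P2)] If $y\in V$, $\dist(x,y)\leq\delta^M$, $\pi(x)=\pi(y)$ and $\dist(\pi(x),H)\geq\delta$, then $\dist(x,y)\leq C_1\delta^{-1}\dist(x,V)$.
\end{itemize}
Property (P1) follows from Lemma \ref{l.ueda}, because the branches of $(\pi|_V)^{-1}$ have lifts of norm comparable to $1$. For (P2), take the branch of $(\pi|_V)^{-1}$ through a point of $V$ nearest to $x$, and let $y'$ be its value at $\pi(x)$. By (P1), $\dist(x,y')\leq C\delta^{-1}\dist(x,V)$, so $\dist(y,y')\leq2C\delta^{M-1}$. By the {\L}ojasiewicz inequality, distinct points of $V$ over $\pi(x)$ are at least a fixed power of $\delta$ apart. So $y=y'$ if $M$ is large.

Each point of $V\setminus\pi^{-1}(H)$ is the center of a \emph{box}. By this we mean bi-Lipschitz holomorphic coordinates $(z,w)\in\CC^r\times\CC^{k-r}$, with $|z|<3$ and $|w|<1$, in which $V=\{w=0\}$ and $\pi$ depends only on $z$. For small $w\neq0$, put
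$$\delta_n:=\frac{e^{-n}}{\log(1/|w|)}$$
and
$$K_w:=\{z:\ |z|\leq1,\ \dist(\pi(f^n(z,w)),H)\geq2\delta_n\text{ for all }n\geq0\}.$$

\begin{lemma}\label{l.shadow}
In each box, for all sufficiently small $w\neq0$, there is a bi-Lipschitz embedding $y:K_w\to V$ such that
$$\dist(f^n(z,w),f^n(y(z)))\to0\qquad\text{for all }z\in K_w.$$
\end{lemma}

\begin{proof}
Let $L\geq2$ be a Lipschitz constant for $f$, for $\pi$ near $V$, and for the coordinate map and its inverse. Put
$$x(z):=(z,w),\qquad\eta_n:=|w|^{2^{n-1}},\qquad t_n:=\frac{\delta_n}{4L^{n+2}}.$$
By \eqref{e.trap}, $\dist(f^n(x(z)),V)\leq\eta_n$ when $w$ is small. All the smallness conditions below follow from the fact that, for each fixed $\tau$,
\begin{equation}\label{e.double}
\sum_{n\geq0}\eta_n^{1/2}\,(L^n/\delta_n)^\tau\longrightarrow0\qquad\text{as }w\to0.
\end{equation}

Let $\Omega_n$ be the $t_n$-neighborhood of $K_w$ in $\CC^r$. We construct holomorphic maps $y_n:\Omega_n\to V$, starting from $y_0(z):=(z,0)$, such that
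\begin{equation}\label{e.ind1}
\pi\circ f^n\circ y_n=\pi\circ f^n\circ x,\qquad\dist(f^n\circ y_n,f^n\circ x)\leq C_1\eta_n/\delta_n
\end{equation}
on $\Omega_n$, and
\begin{equation}\label{e.ind2}
\dist(y_{n+1},y_n)\leq\eta_n^{1/2}\qquad\text{on }\Omega_{n+1}.
\end{equation}

Suppose that $y_n$ is given. Let $z_0\in K_w$, and consider on $B(z_0,t_{n+1})$ the maps
$$a:=\pi\circ f^{n+1}\circ x,\qquad b:=\pi\circ f^{n+1}\circ y_n.$$
We have $\dist(a,a(z_0))\leq\delta_{n+1}/4$ and $\dist(a,b)\leq L^2C_1\eta_n/\delta_n\leq\delta_{n+1}/4$. By connectedness, $y_n=\gamma\circ b$ for a single inverse branch $\gamma$ of $\pi\circ f^{n+1}|_V$ over $B(a(z_0),2\delta_{n+1})$. Set $y_{n+1}:=\gamma\circ a$. The point $y_{n+1}(z)$ is obtained by lifting, from $y_n(z)$, the geodesic segment from $b(z)$ to $a(z)$. So it does not depend on $z_0$.

Apply (P1) to $\gamma$ and to $f^{n+1}\circ\gamma$, which is a branch of $(\pi|_V)^{-1}$. We get
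$$\dist(y_{n+1},y_n)+\dist(f^{n+1}\circ y_{n+1},f^{n+1}\circ x)\leq\frac{C\eta_n}{\delta_n\delta_{n+1}}\leq\eta_n^{1/2}\leq\delta_{n+1}^M.$$
This gives \eqref{e.ind2}. By (P2), it also gives \eqref{e.ind1} for $n+1$, with the same constant $C_1$.

By \eqref{e.ind2}, the maps $y_n$ take values in the box and converge on $K_w$ to a map $y$. In the coordinate $z$, the holomorphic map $y_{n+1}-y_n$ is bounded by $L\eta_n^{1/2}$ on $\Omega_{n+1}$. So its restriction to $K_w$ is $(C\eta_n^{1/2}/t_{n+1})$-Lipschitz: use the Cauchy estimates for points at distance less than $t_{n+1}/2$, and the uniform bound for the others. By \eqref{e.double}, $y-y_0$ is $\frac12$-Lipschitz, so $y$ is bi-Lipschitz. Finally,
$$\dist(f^n\circ y,f^n\circ x)\leq L^n\sum_{i\geq n}\eta_i^{1/2}+C_1\eta_n/\delta_n\longrightarrow0.$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.physical}]
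Cover $V\setminus\pi^{-1}(H)$ by the regions $\{|z|<1\}$ of countably many boxes. Let $K$ be the union, over these boxes, of the Borel sets of points $(z,w)$ with $w$ as in Lemma \ref{l.shadow} and $z\in K_w$. Almost every point of $V$, for the volume of $V$, is generic for $\nu$. By Lemma \ref{l.shadow} and Fubini's theorem, so is Lebesgue almost every point of $K$. Preimages of null sets under $f$ are null. So it suffices to show that almost every orbit in $\cB(V)$ enters $K$.

By minimality of $V$, the set $V\cap\pi^{-1}(H)$ contains no member of $\cV$. Let $g$ be a homogeneous polynomial which vanishes on this set and vanishes identically on no member of $\cV$. By Lemma \ref{l.nonconc},
$$\sup_n\int(|g|\circ f^n)^{-\varepsilon}\,dv_0<\infty.$$
By the lemmas of Borel--Cantelli and Fatou, almost every $x\in\cB(V)$ satisfies
$$|g|(f^n(x))\geq n^{-2/\varepsilon}\ \text{ for large }n,\qquad\limsup_n|g|(f^n(x))>0.$$
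Fix such an $x$ whose orbit does not meet $V$.

Near $V$, the {\L}ojasiewicz inequality bounds a power of $|g|$ by a multiple of $\dist(\cdot,V)+\dist(\pi(\cdot),H)$. Along the orbit of $x$, the first term decays doubly exponentially. So there is $\tau>0$ with $\dist(\pi(f^n(x)),H)\geq n^{-\tau}$ for large $n$.

Moreover, the orbit accumulates on a point of $V\setminus\pi^{-1}(H)$. So there are arbitrarily large $m$ for which $f^m(x)=(z,w)$ lies in one fixed box, with $|z|<1$. By \eqref{e.trap}, $\log(1/|w|)\geq c\,2^m$ with $c=c(x)>0$. For $m$ large and all $n\geq0$, we get
$$2\delta_n\leq2c^{-1}2^{-m}e^{-n}\leq(m+n)^{-\tau}.$$
Hence $f^m(x)\in K$.
\end{proof}

\section{The boundaries of the Julia sets are contained in $\cE$}\label{s.julia}

It remains to compare the Julia sets with the basins. The translated discs in the next proof are borrowed from \cite[\S2.2]{SZ}.

\begin{lemma}\label{l.julia}
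Let $V$ be an attractor of dimension $r$. Then $\cB(V)\cap J_q=\emptyset$ for $q>r$, and $\cB(V)\subset J_q$ for $1\leq q\leq r$.
\end{lemma}

\begin{proof}
Let $\pi:\PP^k\dashrightarrow\PP^r$ be a linear projection, induced by $\Pi$, whose center misses $V$. Over a small forward invariant neighborhood of $V$, the functions $d^{-n}\log\|\Pi\circ F^n\|$ converge uniformly to $G$. They are potentials of forms pulled back from $\PP^r$, whose $(r+1)$-th powers vanish. So $T^{r+1}=0$ near $V$, and the first assertion follows by total invariance.

For the second assertion, let $r\geq1$ and suppose that the forward invariant open set $O:=\cB(V)\setminus J_r$ is nonempty. By Proposition \ref{p.physical}, there is $x\in O$ whose orbit avoids $P$ and accumulates on every point of $V$.

Take a resolution $\sigma:Y\to\PP^k$ adapted to $\PP^k\setminus P$. Partition $\sigma^{-1}(V)$ into finitely many smooth quasi-projective pieces, each contained in a stratum of $Y$. Over a dense Zariski open subset of $V_{\mathrm{reg}}$, the restriction of $\sigma$ to each piece is a submersion to $V$. The measure $T^r\wedge[V]$ is nonzero, and it does not charge proper algebraic subsets because $T$ has bounded potentials. So this open subset contains a point $a$ of its support.

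Choose $n_j\to\infty$ such that $f^{n_j}(x)\to a$ and $b_j:=\sigma^{-1}(f^{n_j}(x))$ converges to a point $b$. On a small ball $B\subset V$ around $a$, there is a holomorphic section $\chi$ of $\sigma$ with $\chi(a)=b$ and with values in the stratum of $b$. In a chart centered at $b$, put $\chi_j:=\chi+b_j$. The $w$-coordinates of $\chi_j$ are nonzero constants, so $\sigma(\chi_j(B))$ avoids $P$. Hence there are holomorphic maps $\gamma_j:B\to\PP^k$ with
$$f^{n_j}\circ\gamma_j=\sigma\circ\chi_j,\qquad\gamma_j(a)=x.$$

By Lemma \ref{l.ueda}, there is a smaller ball $B'\ni a$ with $\gamma_j(B')\subset O$ for all large $j$. So $\sigma\circ\chi_j$ embeds $B'$ in $O$, where $T^r=0$. By slicing and continuity of the potentials, $((\sigma\circ\chi_j)^*T)^r=0$ on $B'$. These embeddings converge uniformly to the inclusion of $B'$. Therefore $T^r\wedge[V]=0$ on $B'$, against the choice of $a$.
\end{proof}

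\begin{proof}[Proof of Theorem \ref{t.A}]
By Lemma \ref{l.julia}, each open set $\cB(V_i)$ is either contained in $J_q$ or disjoint from it. So $\partial J_q\subset\cE$, and $\BD(\cE)<2k$ by Section \ref{s.dim}. If $\PP^k$ is an attractor, then $J_k=\PP^k$. Otherwise all attractors have dimension less than $k$, and $J_k\subset\cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
Let $f$ be the original map, and let $f^m$ be the iterate fixed in Subsection \ref{ss.tree}. The attractors $V_i$ of $f^m$ are superattracting and pairwise disjoint. Item (a) was proved in Section \ref{s.dim}, and (b) and (c) are Propositions \ref{p.acip} and \ref{p.physical}.

By (a), the open set $f(\cB(V_i))$ meets some $\cB(V_j)$. By (c), there is a point $x$ which is generic for $(f^m,\nu_i)$ and such that $f(x)$ is generic for $(f^m,\nu_j)$. So $f_*\nu_i=\nu_j$ and $f(V_i)=V_j$. Since $f^m$ fixes each $V_i$, the map $f$ permutes them.

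By (a) and (c), almost every point is generic, under $f$, for the average of the measures $\nu_i$ along one cycle of this permutation. These averages are therefore the physical measures of $f$. Finally, if $J_k=\PP^k$, then $\PP^k$ is the only attractor by Lemma \ref{l.julia}. Its measure is then $f$-invariant, mixing, and equivalent to Lebesgue measure.
\end{proof}

\begin{remark}
The proof of Theorem \ref{t.escape} is by contradiction, and it gives no explicit value for the gap $2k-\BD(\cE)$. No positive lower bound can depend only on $k$ and $d$. Indeed, by Shishikura's work \cite{Sh} and the density of Misiurewicz parameters in the boundary of the Mandelbrot set, there are PCF quadratic polynomials whose Julia sets have Hausdorff dimension arbitrarily close to $2$. The $k$-fold product of such a polynomial extends to a PCF endomorphism of $\PP^k$ for which $J_k\neq\PP^k$ and $\HD(J_k)$ is close to $2k$.
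\end{remark}

\begin{thebibliography}{DLTW}

\bibitem[As]{As} M. Astorg, \emph{Dynamics of post-critically finite maps in higher dimension}, Ergodic Theory Dynam. Systems 40 (2020), 289--308.

\bibitem[BD]{BD} F. Berteloot and C. Dupont, \emph{Une caract\'erisation des endomorphismes de Latt\`es par leur mesure de Green}, Comment. Math. Helv. 80 (2005), 433--454.

\bibitem[Cr]{Cr} S. Crass, \emph{New light on solving the sextic by iteration: an algorithm using reliable dynamics}, arXiv:1106.3304.

\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, in Holomorphic dynamical systems, Lecture Notes in Math. 1998, Springer, 2010, 165--294.

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. Orsay, 1984--85.

\bibitem[DM]{DM} P. Doyle and C. McMullen, \emph{Solving the quintic by iteration}, Acta Math. 163 (1989), 151--180.

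\bibitem[DLTW]{DLTW} T. Dupuy, A. Levy, T. Tucker and Z. Wang, \emph{PCF all the way down}, arXiv:2611.06106.

\bibitem[Fa]{Fa} N. Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003), 109--122.

\bibitem[FS]{FS} J. E. Forn{\ae}ss and N. Sibony, \emph{Complex dynamics in higher dimension I}, Ast\'erisque 222 (1994), 201--231.

\bibitem[GM]{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[GPS]{GPS} P. Grzegorczyk, F. Przytycki and W. Szlenk, \emph{On iterations of Misiurewicz's rational maps on the Riemann sphere}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 53 (1990), 431--444.

\bibitem[Ji19]{Ji19} Z. Ji, \emph{Non-uniform hyperbolicity in polynomial skew products}, arXiv:1909.06084.

\bibitem[Ji20]{Ji20} Z. Ji, \emph{Structure of Julia sets for post-critically finite endomorphisms on $\PP^2$}, arXiv:2010.11094.

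\bibitem[Jo]{Jo} M. Jonsson, \emph{Some properties of 2-critically finite holomorphic maps of $\PP^2$}, Ergodic Theory Dynam. Systems 18 (1998), 171--187.

\bibitem[Ko]{Ko} S. Koch, \emph{Teichm\"uller theory and critically finite endomorphisms}, Adv. Math. 248 (2013), 573--617.

\bibitem[Ly83]{Ly83} M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems 3 (1983), 351--385.

\bibitem[Ly92]{Ly92} M. Lyubich, \emph{Measure and dimension of Julia sets}, in Problems in holomorphic dynamics, Stony Brook IMS preprint 1992/7.

\bibitem[Pa]{Pa} J. Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000), 335--347.

\bibitem[Ro]{Ro} F. Rong, \emph{The Fatou set for critically finite maps}, Proc. Amer. Math. Soc. 136 (2008), 3621--3625.

\bibitem[Sh]{Sh} M. Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. 147 (1998), 225--267.

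\bibitem[SZ]{SZ} R. Sun and S. Zhao, \emph{Postcritically finite endomorphisms II: algebraic core and Fatou sets}, arXiv:2610.12246.

\bibitem[Ue]{Ue} T. Ueda, \emph{Critical orbits of holomorphic maps on projective spaces}, J. Geom. Anal. 8 (1998), 319--334.

\bibitem[Un]{Un} K. Ueno, \emph{Dynamics of symmetric holomorphic maps on projective spaces}, arXiv:0707.3496.

\bibitem[Ur]{Ur} M. Urba\'nski, \emph{Rational functions with no recurrent critical points}, Ergodic Theory Dynam. Systems 14 (1994), 391--414.

\end{thebibliography}

\end{document}
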